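\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\cor}{\bar r}

\begin{document}
\title{Rota's Basis Conjecture up to a Polylogarithmic Number\\ of Bases in Every Matroid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Rota's basis conjecture asserts that the union of $n$ disjoint bases of a matroid of rank $n$ can be partitioned into $n$ transversal bases. It is the best-known open case of the problem of partitioning a ground set into common independent sets of two matroids. In this paper, we prove that $n-O(\log^6 n)$ disjoint transversal bases always exist. This improves the bound $(1-o(1))n$ of Montgomery and Sauermann. A topological argument first gives nearly $n$ disjoint bases, each within a constant number of elements of being transversal. A new exchange process then spreads the remaining defects so that a sparse random reservoir can repair them. We also give examples showing that the usual method of removing one common independent set at a time can fail at its first step, however many sets are sought.
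\end{abstract}

\section{Introduction}

K\H{o}nig's edge-coloring theorem says that a bipartite graph of maximum degree $k$ is a union of $k$ matchings. Matchings are the common independent sets of two partition matroids, and much effort has gone into finding out how far the theorem extends to other pairs of matroids.

\begin{problem}\label{prob:main}
Let $M_1$ and $M_2$ be matroids on $E$, in each of which $E$ is a union of $k$ independent sets. Partition $E$ into $k$ common independent sets, if this is possible.
\end{problem}

A solution always exists for two strongly base orderable matroids \cite{DM76}. Takazawa and Yokoi \cite{TY19} unified several solvable cases, and found new ones, by using generalized polymatroids to remove one common independent set at a time. For general matroids, deciding whether a solution exists is hard \cite{BS21}. The most prominent case in which a solution is expected is the following, where $M_2$ is a partition matroid whose classes are bases of $M_1$. Given disjoint bases $A_1,\dots,A_n$, call a base \emph{transversal} if it has exactly one element in each $A_i$.

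\begin{conjecture}[Rota's basis conjecture (see \cite{HR94})]\label{conj:rota}
Let $M$ be a matroid of rank $n$ whose ground set is the disjoint union of bases $A_1,\dots,A_n$. Then $M$ has $n$ pairwise disjoint transversal bases.
\end{conjecture}

The conjecture is known for special classes, such as paving matroids \cite{GH06} and real vector spaces of dimension $p\pm1$ for an odd prime $p$ \cite{Dri97,Gly10,HR94}. It also holds with high probability for random spanning trees \cite{Kuh26}. For arbitrary matroids, the natural measure of progress is the number of disjoint transversal bases that can be guaranteed. Geelen and Webb \cite{GW07} obtained $\Omega(\sqrt n)$, Dong and Geelen \cite{DG19} obtained $\Omega(n/\log n)$, and Buci\'c, Kwan, Pokrovskiy, and Sudakov \cite{BKPS20} obtained $(1/2-o(1))n$. After an asymptotic result of Pokrovskiy \cite{Pok20} on partial transversals, the leading term was settled.

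\begin{theorem}[Montgomery and Sauermann \cite{MS25}]
In the setting of Conjecture~\ref{conj:rota}, there are $(1-o(1))n$ pairwise disjoint transversal bases.
\end{theorem}

The companion problem of covering the ground set by few transversal bases also has an asymptotic solution \cite{AMPSZ26,MS25}. Covering results do not imply packing results, because the sets in a partition obtained from a cover may all be incomplete.

In this paper, we reduce the number of missing bases from $o(n)$ to a power of $\log n$. No assumption is made on the matroid or on the arithmetic of $n$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, in the setting of Conjecture~\ref{conj:rota} with $n\ge2$, there are at least $n-C\log^6 n$ pairwise disjoint transversal bases.
\end{theorem}

We have not optimized the exponent, and the exact conjecture remains open.

The proof, given in Section~\ref{sec:main}, draws on several earlier ideas. We first set aside sparse random reservoirs. Random subsets were used for Rota's conjecture in \cite{DG19,MS25}, and our count of flats is in the spirit of Karger \cite{Kar98}. From the other elements we build $n-O(\log^5n)$ disjoint bases, each having only a constant number of \emph{surplus} elements beyond a partial transversal. This step combines the iterative refinement of Linhares, Olver, Swamy, and Zenklusen \cite{LOSZ20} with the degree theorem behind the optimal colored Tverberg theorem \cite{BMZ15,VZ11}. The topological use of the lattice of flats in this area goes back to Aharoni and Berger \cite{AB06}.

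The main new ingredient is an exchange process that moves the surplus elements, without creating more, until many of them can be replaced from disjoint sources. Its analysis, by freezing some positions while the others move, was suggested by the work of Hatami and Shor \cite{HS08} on Latin squares. We then eliminate surplus elements by taking elements from other bases, as in the cascades of \cite{BKPS20}, and mending all the affected bases from the reservoirs. Finally, in Section~\ref{sec:example}, we give an example that indicates why we construct all the bases together.

\section{Preliminaries}

This section collects the known results that we use. See \cite{Oxl11,Schr03} for background on matroids. We write $[n]=\{1,\dots,n\}$, and logarithms are to base $2$. Parts of a partition may be empty.

\subsection{Matroid}

Let $M$ be a matroid on $E$ with rank function $r$ and closure operator $\cl$. The \emph{corank} of $S\subseteq E$ is $\cor(S)=r(E)-r(S)$. A \emph{hyperplane} is a flat of corank one. We abbreviate $S\cup\{e\}$ and $S\setminus\{e\}$ to $S+e$ and $S-e$.

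For a base $B$ and $z\notin B$, let $C(z,B)$ be the set of elements of $B$ in the unique circuit of $B+z$. For $B'\subseteq B$, we have $z\in\cl(B')$ if and only if $C(z,B)\subseteq B'$.

A chain $\emptyset=S_0\subsetneq S_1\subsetneq\dots\subsetneq S_\ell=S$ divides $S$ into \emph{blocks} $D=S_t\setminus S_{t-1}$. Each block carries the minor $M_D=(M|S_t)/S_{t-1}$, whose rank function we denote by $r_D$. A union of independent sets (resp.,\ bases) of these minors, one from each block, is an independent set (resp.,\ a base) of $M|S$.

The following two statements are standard consequences of the matroid union theorem.

\begin{theorem}[see {\cite[Chapter 42]{Schr03}}]\label{thm:union}
Let $k$ be a positive integer.
\begin{itemize}
\item[\rm(a)] A set $S$ is a union of $k$ independent sets if and only if $|U|\le k\,r(U)$ for all $U\subseteq S$. Such sets are the independent sets of a matroid $M^k$, whose rank function is $r^k(S)=\min\{|S\setminus U|+k\,r(U)\mid U\subseteq S\}$.
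\item[\rm(b)] Let $I_1,\dots,I_k$ be independent sets, possibly empty, that are disjoint from $S$. They can be extended to bases by pairwise disjoint subsets of $S$ if and only if $|S\setminus F|\ge\sum_{c=1}^k\cor(F\cup I_c)$ for every flat $F$.
\end{itemize}
\end{theorem}

\begin{theorem}[Edmonds (see {\cite[Chapter 41]{Schr03}})]\label{thm:intersection}
For two matroids on $S$ with rank functions $r_1$ and $r_2$, the largest size of a common independent set is $\min\{r_1(U)+r_2(S\setminus U)\mid U\subseteq S\}$.
\end{theorem}

\begin{theorem}[Brualdi \cite{Bru69}]\label{thm:brualdi}
For bases $A$ and $B$, there is a bijection $\pi:A\to B$ such that $\pi(z)\in C(z,B)$ for every $z\in A\setminus B$.
\end{theorem}

\subsection{Chessboard Complex and Other Tools}

The \emph{chessboard complex} $\Delta_{p,p-1}$ is the simplicial complex of matchings in the complete bipartite graph with color classes $\Z/p$ and $[p-1]$. The group $\Z/p$ acts on it by translation, and hence on its $d$-fold join $\Delta_{p,p-1}^{*d}$. This join is an orientable pseudomanifold of dimension $d(p-1)-1$. Let $W_p$ be the space of vectors in $\R^{\Z/p}$ with coordinate sum zero. The unit sphere $S(W_p^{\oplus d})$ has the same dimension as the join.

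\begin{theorem}[Vre\'cica and \v{Z}ivaljevi\'c \cite{VZ11}; see also \cite{BMZ15}]\label{thm:degree}
For a prime $p$, every continuous $\Z/p$-equivariant map $\Delta_{p,p-1}^{*d}\to S(W_p^{\oplus d})$ has nonzero degree.
\end{theorem}

To pass from primes to general $n$, we use a form of the three primes theorem.

\begin{theorem}[see Matom\"aki, Maynard, and Shao \cite{MMS17}]\label{thm:primes}
Every sufficiently large odd integer $k$ is a sum of three primes, each within $k^{0.6}$ of $k/3$.
\end{theorem}

We also use the Chernoff bound in the following form: a binomial random variable with mean $\mu$ differs from $\mu$ by more than $\mu/2$ with probability at most $2e^{-\mu/12}$.

\section{Packing Transversal Bases}\label{sec:main}

In this section, we prove Theorem~\ref{thm:main}. Section~\ref{sec:general} describes the method. Section~\ref{sec:reservoir} constructs the reservoirs, and Section~\ref{sec:initial} constructs the nearly transversal bases. Section~\ref{sec:spread} analyzes the exchange process, and Section~\ref{sec:repair} completes the proof.

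Throughout, $M$ is a matroid of rank $n$ on the disjoint union $E$ of bases $A_1,\dots,A_n$. We may assume that $n$ is sufficiently large, and we put $L=\log n$. The sets $A_i$ are called \emph{rows} and are identified with their indices. For $J\subseteq[n]$, let $A_J=\bigcup_{j\in J}A_j$. A set is \emph{rainbow} if it has at most one element in each row. Since rows are bases, we have $|A_i\setminus F|\ge\cor(F)$ for every row $A_i$ and every flat $F$.

\subsection{General Method}\label{sec:general}

We work with families of bases that are close to being transversal.

\begin{definition}
A \emph{column} is a pair $(B,X)$ of a base $B$ and a rainbow set $X\subseteq B$. The elements of $B\setminus X$ are \emph{surplus}, and the column \emph{misses} the rows disjoint from $X$. An \emph{arrangement} of size $k$ is a family of columns $(B_c,X_c)$, $c\in[k]$, with pairwise disjoint bases, such that
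\begin{itemize}
\setlength{\itemsep}{0mm}
\item[(A1)] each column has at most $42$ surplus elements,
\item[(A2)] each row contains at most $42$ surplus elements, and
\item[(A3)] each row is missed by at most $42$ columns.
\end{itemize}
Its \emph{support} is $\bigcup_cB_c$, and its \emph{defect} is the total number of surplus elements.
\end{definition}

A column misses as many rows as it has surplus elements. An arrangement of size $k$ and defect $N$ contains at least $k-N$ transversal bases. We shall construct an arrangement of size $n-O(L^5)$ and then lower its defect below $L^6$, by means of the following exchanges.

Let $(B,X)$ be a column, let $y\in B$, and let $A_i$ be a row disjoint from $X-y$. An \emph{augmenting sequence} from $i$ to $y$ is a sequence $z_1,x_1,\dots,z_u,x_u$ such that
\begin{itemize}
\setlength{\itemsep}{0mm}
\item $z_1\in A_i$ and $x_u=y$,
\item $z_v\notin B$ and $x_v\in C(z_v,B)$ for all $v$, and
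\item for $v<u$, we have $x_v\in X-y$, and $z_{v+1}$ lies in the row of $x_v$.
\end{itemize}

\begin{lemma}\label{lem:augment}
Given such a sequence, there is a column $(B',X')$ with $B'\subseteq(B-y)\cup\{z_1,\dots,z_u\}$ and $B'\setminus X'=(B\setminus X)-y$, such that $X'$ meets $A_i$ and every row met by $X-y$.
\end{lemma}
\begin{proof}
If $x_{v'}\in C(z_v,B)$ for some $v'>v$, delete the terms between $z_v$ and $x_{v'}$. The result is again an augmenting sequence, so we may assume that there is no such pair. Then the $x_v$ are distinct. Obtain $B'$ and $X'$ from $B$ and $X$ by removing all $x_v$ and adding all $z_v$. By induction on $v$, the circuit in $B+z_v$ shows that $x_v\in\cl(B')$. Hence $B'$ is a base. The other assertions follow from the definition of the sequence.
\end{proof}

To eliminate a surplus element $y$ of $B_c$, we need an element outside the hyperplane $\cl(B_c-y)$. The difficulty is that many columns may have the same hyperplane, or closely related ones, and so compete for the same few elements. The next proposition removes this obstacle.

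\begin{proposition}\label{prop:spread}
Suppose that an arrangement has defect $N\ge1$, and let $m$ be a positive integer with $N\ge3000\,m\log^3(4N)$. Then there is an arrangement with the same size and support that satisfies one of the following.
\begin{itemize}
\item[\rm(i)] Its defect is less than $N$.
\item[\rm(ii)] Its defect is $N$, and there are distinct columns $c_1,\dots,c_m$, surplus elements $y_t\in B_{c_t}$, and pairwise disjoint rainbow sets $Z_t$ with $|Z_t|\ge n/4$ and $Z_t\cap\cl(B_{c_t}-y_t)=\emptyset$ for all $t\in[m]$.
\end{itemize}
\end{proposition}

\subsection{Reservoirs}\label{sec:reservoir}

Put $\rho=\lceil10^{10}L^4\rceil$, $T=6\lceil L\rceil$, and $\delta=2T\rho$. Thus $\delta=O(L^5)$.

\begin{lemma}\label{lem:sample}
There are pairwise disjoint sets $R_1,\dots,R_T\subseteq E$, with union $R^*$, such that the following hold for all $t\in[T]$, all flats $F$, all $J\subseteq[n]$, and all integers $s$ with $1\le s\le0.6n$.
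\begin{itemize}
\setlength{\itemsep}{0mm}
\item[\rm(R1)] Each row contains at most $2\rho$ elements of $R_t$.
\item[\rm(R2)] $|R^*\setminus F|\le(\delta/n)|E\setminus F|$.
\item[\rm(R3)] If $|J|=s$ and $r(F)\le1.5s$, then $|R_t\cap(A_J\setminus F)|\ge\rho s/20$.
\item[\rm(R4)] If $\cor(F)=s$ and $|J|\le1.5s$, then $|R_t\setminus(A_J\cup F)|\ge\rho s/20$.
\end{itemize}
\end{lemma}
\begin{proof}
Independently for each element, put it into $R_t$ with probability $\rho/n$ for each $t$, and into none of the sets otherwise.

For a flat $F\ne E$, let $a(F)=\min_i|A_i\setminus F|$, so that $a(F)\ge\cor(F)\ge1$. If $a(F)=a$, then $F$ is spanned by $n-a$ elements of one row and at most $a$ further elements. Hence there are at most $n\cdot n^a(n^2+1)^a\le n^{5a}$ such flats.

We assign a positive integer $a$ to each of the sets $Q$ to be controlled:
\begin{center}
\begin{tabular}{llll}
 & set $Q$ & value of $a$ & number of sets for this $a$\\\hline
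(R1) & $A_i$ & $1$ & $n$\\
(R2) & $E\setminus F$, with $F\neq E$ & $a(F)$ & at most $n^{5a}$\\
(R3) & $A_J\setminus F$ & $s$ & at most $n^a(n^2+1)^{1.5a}$\\
(R4) & $E\setminus(A_J\cup F)$ & $a(F)\ge s$ & at most $n^{5a}(n+1)^{1.5a}$
\end{tabular}
\end{center}
Counting row by row gives $|Q|\ge na/10$ in every case, and at most $n^{8a}$ sets receive the value $a$. By the Chernoff bound, the probability that some $|R_t\cap Q|$ or $|R^*\cap Q|$ deviates from its mean by more than half of the mean is at most
\[
\sum_{a\ge1}2(T+1)n^{8a}e^{-\rho a/120}<1.
\]
Any outcome with no such deviation satisfies (R1)--(R4).
\end{proof}

We fix these sets and call them \emph{reservoirs}. The next lemma shows that a partly used reservoir still provides short augmenting sequences between most rows of any column.

Let $R$ be a reservoir, let $W\subseteq R$, and let $(B,X)$ be a column with $B\cap R\subseteq W$ and $|B\setminus X|\le42$. Write $B=\{b_1,\dots,b_n\}$ so that $X\cap A_j=\{b_j\}$ whenever $X$ meets $A_j$. Define the \emph{exchange digraph} on $[n]$ by drawing an arc from $j$ to $j'$ if $X$ meets $A_j$ and $b_{j'}\in C(z,B)$ for some $z\in(R\setminus W)\cap A_j$.

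\begin{lemma}\label{lem:route}
Suppose that $20|W|/\rho+1680\le d\le n/10$. Then there is a set of at least $n-2d$ rows, all met by $X$, such that the exchange digraph has a path with at most $4L$ arcs from any one of them to any other.
\end{lemma}
\begin{proof}
Let $W'$ consist of $W$ and the elements of $R$ in the missed rows. By (R1), we have $|W'|\le|W|+84\rho\le\rho d/20$. For $I\subseteq[n]$, let $\Gamma^+(I)$ and $\Gamma^-(I)$ be its out-neighborhood and in-neighborhood, both taken to include $I$.

Let $|I|=s$ with $1\le s\le0.6n$. The flat spanned by $\{b_j\mid j\in\Gamma^+(I)\}$ contains $(R\setminus W')\cap A_I$. Hence, if $|\Gamma^+(I)|\le1.5s$, then (R3) gives $\rho s/20\le|W'|$, and so $s\le d$. The flat spanned by $\{b_j\mid j\notin I\}$ has corank $s$ and contains every element of $R\setminus W'$ outside the rows $\Gamma^-(I)$. Hence, if $|\Gamma^-(I)|\le1.5s$, then (R4) again gives $s\le d$.

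Let $\Gamma$ be either $\Gamma^+$ or $\Gamma^-$. Take a maximal set $J$, possibly empty, with $|J|\le0.6n$ and $|\Gamma(J)|\le1.5|J|$. Then $|J|\le d$. If $I$ is nonempty, disjoint from $J$, and of size at most $n/2$, then maximality gives
\[
|\Gamma(I)\setminus\Gamma(J)|>1.5|I|.
\]
The set $\Gamma(I)\setminus\Gamma(J)$ is again disjoint from $J$. Starting with a single row outside $J$ and iterating, we therefore obtain more than $n/2$ rows within $2L$ steps.

Thus all but $2d$ rows reach more than $n/2$ rows, and are reached from more than $n/2$ rows, within $2L$ steps. Between any two of these rows there is a path as required. Each of them has an outgoing arc, and so is met by $X$.
\end{proof}

\subsection{An Initial Arrangement}\label{sec:initial}

The aim of this subsection is the following.

\begin{proposition}\label{prop:initial}
There is an arrangement of size $n-O(L^5)$ whose support is disjoint from $R^*$.
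\end{proposition}

We need three lemmas. The first selects subsets that meet all rows equally.

\begin{lemma}\label{lem:select}
Let $S\subseteq E$, and let $q$ and $t$ be positive integers. Suppose that
\[
|S\setminus(F\cup A_J)|\ge t(n-|J|)-q\,r(F)
\]
for all flats $F$ and all $J\subseteq[n]$. Then $S$ contains an independent set of $M^q$ with exactly $t$ elements in each row.
\end{lemma}
\begin{proof}
Let $r'$ be the rank function of the partition matroid that allows $t$ elements per row, and let $U\subseteq S$. By Theorem~\ref{thm:union}(a), we have $r^q(U)\ge|U\setminus F|+q\,r(F)$ for some flat $F$. Also, $r'(S\setminus U)=|S\setminus(U\cup A_J)|+t|J|$ for some $J$. By the hypothesis, these two ranks sum to at least $tn$. Apply Theorem~\ref{thm:intersection}.
\end{proof}

The second lemma splits such a set with constant error. Its proof adapts iterative refinement \cite{LOSZ20}.

\begin{lemma}\label{lem:split}
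Let $P\subseteq E$ be a union of $q$ disjoint bases with exactly $q$ elements in each row. Let $q=q_1+\dots+q_4$ with integers $q_h\ge5$. Then $P$ has a partition $\{P_1,\dots,P_4\}$ such that each $P_h$
\begin{itemize}
\setlength{\itemsep}{0mm}
\item has between $q_h-4$ and $q_h+4$ elements in each row,
\item is independent in $M^{q_h+4}$, and
\item contains $q_h-4$ disjoint bases.
\end{itemize}
\end{lemma}
\begin{proof}
We maintain vectors $x_1,\dots,x_4\in[0,1]^P$ with $\sum_hx_h(e)=1$ for all $e\in P$, and, for each $h$, a chain dividing $P$ into blocks. Initially $x_h(e)=q_h/q$ and each chain has a single block. A variable is never changed once it is integral.

For each $h$, call a row, or a block of the $h$-th chain, \emph{live} if $x_h$ has at least five fractional entries on it. We maintain the following conditions, which hold initially. On a live row, the entries of $x_h$ sum to $q_h$. On a live block $D$,
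\begin{equation}\label{eq:block}
x_h(S)\le q_h\,r_D(S)\quad(S\subseteq D),\qquad x_h(D)=q_h\,r_D(D).
\end{equation}

If a nonempty proper subset $S$ of a live block $D$ gives equality in \eqref{eq:block}, refine the chain by replacing $D$ with $S$ followed by $D\setminus S$. The new minors are $M_D|S$ and $M_D/S$, and both new blocks satisfy \eqref{eq:block}.

Otherwise, suppose that there are $\phi>0$ fractional variables. Consider the equations belonging to the elements with a fractional variable, to the live rows, and to the live blocks. Their number is at most $\phi/2+\phi/5+\phi/5<\phi$. We can therefore move the fractional variables in a nonzero direction preserving all these equations. Do so until a variable becomes integral or a refinement becomes possible.

The process ends with integral vectors, which define the partition. Each final block $D$ satisfied \eqref{eq:block} at the first moment when it existed and was not live. At most four of its variables changed afterwards, and zero variables stayed zero. Hence, for all $S\subseteq D$,
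\[
|P_h\cap S|\le(q_h+4)\,r_D(S),\qquad
|P_h\cap(D\setminus S)|\ge(q_h-4)\bigl(r_D(D)-r_D(S)\bigr).
\]
By Theorem~\ref{thm:union}, the set $P_h\cap D$ is a union of $q_h+4$ independent sets of $M_D$ and contains $q_h-4$ disjoint bases of $M_D$. Taking unions over the blocks gives the last two assertions. The first holds because at most four variables of a row changed after it ceased to be live.
\end{proof}

The third lemma is the topological step.

\begin{lemma}\label{lem:prime}
Let $p$ be an odd prime, and let $M'$ be a matroid on $V$ whose rank function satisfies $|S|<p\,r'(S)$ for every nonempty $S\subseteq V$. Let $V$ be divided into classes of size at most $p-1$. Then $V$ has a partition into $p$ independent sets of $M'$, each with at most one element in every class.
\end{lemma}
\begin{proof}
By adding coloops, we may assume that there are $d\ge1$ classes, all of size exactly $p-1$. Put $\nu=|V|=d(p-1)$. The faces of $\Delta_{p,p-1}^{*d}$ are the tuples $(V_c)_{c\in\Z/p}$ of disjoint subsets of $V$, each with at most one element in every class. If the lemma fails, then every nonempty face satisfies $1\le\sum_cr'(V_c)\le\nu-1$.

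Map each nonempty face $(V_c)_c$ to the tuple of the closures of the $V_c$ in $M'$. Let $\Pi$ be the image, ordered by componentwise inclusion. The map is order preserving and equivariant. By barycentric subdivision, it induces an equivariant map from $\Delta_{p,p-1}^{*d}$ to the order complex $|\Pi|$. The total rank strictly increases along a chain in $\Pi$, so $\dim|\Pi|\le\nu-2$.

No tuple in $\Pi$ is constant. Indeed, if $p$ disjoint sets had the same nonempty closure $F$, then $|F|\ge p\,r'(F)$. Since $p$ is prime, $\Z/p$ acts freely on $\Pi$, and hence on $|\Pi|$. The sphere $S(W_p^{\oplus d})$ is $(\nu-2)$-connected, so an equivariant map from $|\Pi|$ to it can be built skeleton by skeleton. This map is null-homotopic because $\dim|\Pi|\le\nu-2$. The composite map from $\Delta_{p,p-1}^{*d}$ to the sphere thus has degree zero, contradicting Theorem~\ref{thm:degree}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:initial}]
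Let $k$ be the largest odd integer with $k+19\le n-3\delta$, and put $q=k+19$.

\medskip\noindent\emph{Step 1: avoiding the reservoirs.}
We apply Lemma~\ref{lem:select} to $E\setminus R^*$ with $t=q$. Write $s=\cor(F)$, $j=|J|$, and $Q=E\setminus(F\cup A_J)$. We must show that $|Q\setminus R^*|\ge q(s-j)$, and we may assume $j<s$.

If $s>n-2\delta$, then by (R1) each of the $n-j$ rows outside $J$ has at least $s-\delta\ge q$ elements of $Q\setminus R^*$, which suffices. Let $s\le n-2\delta$. We have $|E\setminus F|\le|Q|+nj$ and $|Q|\ge(n-j)s\ge n(s-j)+2\delta j$. Hence (R2) gives
\[
|Q\setminus R^*|\ge(1-\delta/n)|Q|-\delta j\ge(n-\delta)(s-j)\ge q(s-j).
\]
We obtain a set $P\subseteq E\setminus R^*$ that has $q$ elements in each row and is a union of $q$ disjoint bases.

By Theorem~\ref{thm:primes}, write $k=p_1+p_2+p_3$ with primes $p_h\ge n/4$. Apply Lemma~\ref{lem:split} with $q_h=p_h+4$ for $h\le3$ and $q_4=7$. Then $P_4$ has at most $11$ elements in each row and contains disjoint bases $Y_1,Y_2,Y_3$. Fix $h\le3$ and put $p=p_h$. We construct $p$ columns inside $P_h\cup Y_h$.

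\medskip\noindent\emph{Step 2: preparing for Lemma~\ref{lem:prime}.}
The set $P_h$ has at least $p$ elements in each row and is independent in $M^{p+8}$. Thus $|P_h\setminus(F\cup A_J)|\ge p(n-|J|)-(p+8)r(F)$. This is at least $(p-8)(n-|J|)-p\,r(F)$ if $r(F)\le n-|J|$, and otherwise the latter quantity is negative. By Lemma~\ref{lem:select}, $P_h$ contains an independent set of $M^p$ with $p-8$ elements in each row. Since $P_h$ contains $p$ disjoint bases, this set extends to an independent set $Z\subseteq P_h$ of $M^p$ with $|Z|=pn$. Each row has between $p-8$ and $p+8$ elements of $Z$.

Take a maximal chain $\emptyset=S_0\subsetneq\dots\subsetneq S_\ell=Z$ of sets with $|S_t|=p\,r(S_t)$, and let $D_1,\dots,D_\ell$ be its blocks. Then $\ell\le n$. Each block $D$ satisfies $|D|=p\,r_D(D)\ge p$. By maximality, $|S|<p\,r_D(S)$ for every nonempty proper subset $S$ of $D$. Any $u$ blocks meet at least $up/(p+8)\ge u/2$ rows. By Hall's theorem, we can delete one element from each block while deleting at most two from any row.

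Take the direct sum of the minors $M_{D_t}$ with these elements deleted. Add $\ell-1$ \emph{dummy} elements as coloops, and truncate to rank $n$. The resulting matroid $M'$ has $pn-1$ elements. It satisfies the strict inequality of Lemma~\ref{lem:prime}, since the direct sum does and $pn-1<pn$.

From the remaining elements of $Z$ in each row, form a \emph{main class} of $p-1$ elements, or of all of them if there are fewer. A main class has at least $p-10$ elements. At most $9$ elements of each row and fewer than $n$ dummies are left over. Divide them into at most $41$ further classes of size at most $p-1$.

\medskip\noindent\emph{Step 3: forming the columns.}
Lemma~\ref{lem:prime} gives a partition into independent sets $V_1,\dots,V_p$ of $M'$. Each has at most $n$ elements, and hence at least $n-1$. Let $I_c$ be $V_c$ without its dummies, and let $X_c$ be the part of $V_c$ in the main classes. Then $I_c$ is independent in $M$, and $X_c$ is rainbow with $|X_c|\ge n-42$.

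We claim that every flat $F$ of $M$ satisfies
\begin{equation}\label{eq:complete}
\sum_{c=1}^p\cor(F\cup I_c)\le\cor(F).
\end{equation}
Write $\cor(F\cup I_c)=\sum_{t=1}^{\ell}g_{c,t}$, where $g_{c,t}=r(F\cup I_c\cup S_t)-r(F\cup I_c\cup S_{t-1})$. Submodularity gives two bounds:
\[
g_{c,t}\le r_{D_t}(D_t)-|I_c\cap D_t|,\qquad g_{c,t}\le r(F\cup S_t)-r(F\cup S_{t-1}).
\]
The sets $I_c$ cover all but one element of $D_t$, so the first bound gives $\sum_cg_{c,t}\le1$. The second shows that this sum is nonzero for at most $\cor(F)$ values of $t$. This proves \eqref{eq:complete}.

As $|Y_h\setminus F|\ge\cor(F)$, Theorem~\ref{thm:union}(b) extends the sets $I_c$ to disjoint bases $B_c$ by elements of $Y_h$. Doing this for $h=1,2,3$ gives $k$ columns $(B_c,X_c)$ satisfying (A1). Each row contains at most $3\cdot9+11$ surplus elements and is missed by at most $3\cdot10$ columns. Thus (A2) and (A3) also hold.
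\end{proof}

\subsection{Spreading the Surplus Elements}\label{sec:spread}

We now prove Proposition~\ref{prop:spread}. Fix the arrangement and the integer $m$, and put $\Lambda=\log(4N)$. By (A1) and (A2), we can greedily \emph{mark} at least $N/84$ surplus elements, no two in the same row or column. A column with a marked element is called a \emph{token}.

A \emph{type} is a pair $(y,H)$ of a hyperplane $H$ and an element $y\notin H$. A token $c$ with marked element $y_c$ has the type $(y_c,H_c)$, where $H_c=\cl(B_c-y_c)$. We draw an \emph{arc} from $(y,H)$ to $(y',H')$ if $y'\notin H$, and we speak of arcs between tokens through their types. There are two kinds of \emph{moves}.
\begin{description}
\item[Rotation.] Along a directed cycle of distinct tokens, each token replaces its marked element with the marked element of its successor.
\item[Flip.] If $X_c$ has an element $x$ in the row of $y_c$, replace $X_c$ with $X_c-x+y_c$ and move the mark to $x$.
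\end{description}
Each move yields an arrangement with the same support and defect. The set of rows containing marks does not change, and neither do the rows missed by each column.

If some sequence of moves puts a marked element into a column that misses its row, we add it to the rainbow set of that column and obtain conclusion (i). From now on, assume that this never happens. In particular, every token can always be flipped.

For a set $S$ of tokens, an \emph{$S$-move} is a move involving only tokens of $S$. A type is \emph{attainable} for $S$ if some sequence of $S$-moves from the current arrangement, possibly empty, gives that type to a token of $S$. To \emph{park} an attainable type is to perform such a sequence and then remove the token from $S$. A parked token keeps its type during later $S$-moves. Parking never enlarges the set of attainable types.

Fix flats $G_1,\dots,G_n$ of corank at most $m$. Call $S$ \emph{trapped} if every attainable type $(y,H)$ satisfies $G_j\subseteq H$ for at least $3n/4$ indices $j$. A trapped set remains trapped after parking. We shall show that trapped sets are small. The first step is to park a few tokens that can serve as exchange partners for all the types that remain.

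\begin{lemma}\label{lem:park}
If $S$ is trapped, then we can park at most $8m\Lambda^2$ tokens so that the following holds. The types that remain attainable can be divided into classes $\K$. Each class has a set $P_\K$ of newly parked tokens and flats $G_{\K,1},\dots,G_{\K,n}$. The sets $P_\K$ are pairwise disjoint, and every $\tau=(y,H)\in\K$ satisfies:
\begin{itemize}
\item[\rm(a)] for at least $n/2$ indices $j$, we have $G_{\K,j}\subseteq H$ and $y\in\cl(G_{\K,j}\cup\{y_b\mid b\in P_\K\})$;
\item[\rm(b)] from every $b\in P_\K$ there is a directed path to $\tau$ through parked tokens.
\end{itemize}
\end{lemma}
\begin{proof}
A \emph{frame} $(D,U)$ is a family of pairs of flats $D_j\subseteq U_j$, $j\in[n]$. Its \emph{width} is $\frac1n\sum_j(r(U_j)-r(D_j))$. A type $(y,H)$ \emph{fits} the frame at $j$ if $D_j\subseteq H$ and $y\in U_j$. Note that this forces $D_j\ne U_j$. Put
\[
\eta=\frac1{4\Lambda},\qquad\lambda(w)=\log\max\{1,4w\},\qquad f(w)=\frac2\eta\,w\lambda(w).
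\]
We prove the following claim by induction on the integer $nw$.

\medskip\noindent\emph{Claim. Let $(D,U)$ have width $w$, and let $\C$ be a set of types, each fitting it at $(1/2+\eta\lambda(w))n$ or more indices. Then we can park at most $f(w)$ tokens so that the conclusion of the lemma holds for the types in $\C$ that remain attainable.}

\medskip
The lemma is the case $D_j=G_j$ and $U_j=E$, with $\C$ the set of all attainable types. Indeed, in that case $w\le m\le N$, and so $\lambda(w)\le\Lambda$.

If no type in $\C$ is attainable, there is nothing to do. Otherwise $w\ge1/2$, and hence
\begin{equation}\label{eq:lambda}
\lambda(w')\le\lambda(w)-1\qquad(0\le w'\le w/2).
\end{equation}
Park a type in $\C$ and call its token the \emph{root}. We grow two sets $P^+$ and $P^-$ of parked tokens, both initially consisting of the root. They determine flats between $D_j$ and $U_j$, namely
\[
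F_j=\cl\bigl(D_j\cup\{y_b\mid b\in P^+,\ y_b\in U_j\}\bigr),\qquad
K_j=U_j\cap\bigcap_{b\in P^-:\,D_j\subseteq H_b}H_b.
\]
Let $w^+$ and $w^-$ be the widths of $(D,F)$ and $(K,U)$. The two sets are extended by the following rules.
\begin{itemize}
\item We may park an attainable $(y,H)\in\C$ and add it to $P^+$ if it has an arc to a member of $P^+$, and $y\in U_j\setminus F_j$ for at least $\eta n$ indices $j$.
\item We may park an attainable $(y,H)\in\C$ and add it to $P^-$ if it has an arc from a member of $P^-$, and $D_j\subseteq H$ and $K_j\not\subseteq H$ for at least $\eta n$ indices $j$.
\end{itemize}
Every member of $P^+$ has a path to the root, and the root has a path to every member of $P^-$. The root contributes at least $1/2$ to each of $w^+$ and $w^-$, and each extension adds at least $\eta$ to the corresponding width. Hence $\eta|P^+|\le w^+\le w$ and $\eta|P^-|\le w^-\le w$.

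Call $P^+$ or $P^-$ \emph{closed} if it cannot be extended. A closed set stays closed under further parking. While neither set is closed, extend one that is no larger than the other. When this ends, their sizes differ by at most one. If a closed set has its width $w^\pm$ at most $w/2$, stop. Otherwise extend the other set until it too is closed. The number of parked tokens is $|P^+|+|P^-|-1$, so we arrive at one of three cases. In each case we discard the types that are no longer attainable.

\smallskip\noindent\emph{Case 1: $P^+$ is closed, $w^+\le w/2$, and at most $2w^+/\eta$ tokens are parked.}
Since $P^+$ is closed, a type with an arc to $P^+$ fits $(D,F)$ at all but at most $\eta n$ of the indices where it fits $(D,U)$. A type $(y,H)$ with no such arc has $y_b\in H$ for all $b\in P^+$, so it fits $(F,U)$ wherever it fits $(D,U)$. By \eqref{eq:lambda}, the induction hypothesis applies to these two sets of types, one after the other. The total number of parked tokens is at most
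\[
2w^+/\eta+f(w^+)+f(w-w^+)\le f(w).
\]

\smallskip\noindent\emph{Case 2: $P^-$ is closed, $w^-\le w/2$, and at most $2w^-/\eta$ tokens are parked.}
A type with an arc from $P^-$ fits $(K,U)$ at all but at most $\eta n$ of the indices where it fits $(D,U)$. A type $(y,H)$ with no such arc has $y\in H_b$ for all $b\in P^-$, so it fits $(D,K)$ wherever it fits $(D,U)$. We conclude as in Case~1.

\smallskip\noindent\emph{Case 3: both sets are closed, $w^+,w^->w/2$, and at most $2w/\eta$ tokens are parked.}
Let $\K$ consist of the types having both an arc to $P^+$ and an arc from $P^-$. Put $P_\K=P^+$ and $G_{\K,j}=D_j$. As in Case~1, these types fit $(D,F)$ at $n/2$ or more indices, which gives (a). The paths through the root give (b). Apply induction with $(F,U)$ to the types with no arc to $P^+$. Then apply it with $(D,K)$ to the remaining types outside $\K$, which have no arc from $P^-$. Both frames have width less than $w/2$. By \eqref{eq:lambda}, the total number of parked tokens is at most $2w/\eta+2f(w/2)\le f(w)$.
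\end{proof}

We say that a token of $S$ \emph{can visit} a row if some sequence of $S$-moves puts its mark in that row. Different rows may require different sequences. The next lemma shows that a fixed number of additional tokens doubles the number of rows that some token can visit.

\begin{lemma}\label{lem:double}
Let $t\ge0$ be an integer. If $S$ is trapped and $|S|\ge1+32tm\Lambda^2$, then some token of $S$ can visit at least $2^t$ rows.
\end{lemma}
\begin{proof}
We use induction on $t$, the case $t=0$ being trivial. For $t\ge1$, apply Lemma~\ref{lem:park} four times in succession, and let $S'$ be the remaining set. All sequences of moves below start from the arrangement now reached. By induction, there is a token $c\in S'$ for which the set $J$ of rows that it can visit by $S'$-moves has size $s\ge2^{t-1}$. For $j\in J$, let $x_j$ be the present element of $X_c$ in row $j$.

We order $J$ as $j_1,\dots,j_s$ and define types $\tau_1,\dots,\tau_s$. Given $j_1,\dots,j_{u-1}$, take a sequence of $S'$-moves during which the mark of $c$ lies in some other row. Stop at the first such moment, let $j_u$ be that row, and flip $c$. Up to that moment, $X_c$ has changed only in the rows $j_1,\dots,j_{u-1}$. Hence $c$ attains a type $\tau_u=(x_{j_u},H_u)$, and
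\begin{equation}\label{eq:triangular}
x_{j_u}\notin H_u,\qquad x_{j_v}\in H_u\quad(v>u).
\end{equation}

Consider one of the four applications of Lemma~\ref{lem:park}. Each $\tau_u$ belongs to one of its classes. By averaging, there is an index $j$ for which at least $s/2$ of these types satisfy the two conditions in (a). Let $\Sigma_\K$ be the set of indices $u$ of such types in the class $\K$.

Suppose that $\Sigma_\K\neq\emptyset$, and let $F=\bigcap_{u\in\Sigma_\K}H_u$. Then $G_{\K,j}\subseteq F$. The elements $x_{j_u}$, $u\in\Sigma_\K$, are independent in $M/F$ by \eqref{eq:triangular}. By (a), they lie in $\cl(F\cup\{y_b\mid b\in P_\K\})$. Therefore at least $|\Sigma_\K|$ tokens $b\in P_\K$ have $y_b\notin F$. For each such $b$, some $\tau_u$ with $u\in\Sigma_\K$ has an arc to $b$. By (b), this arc lies on a directed cycle whose other vertices are parked. Bringing $c$ to the type $\tau_u$ and rotating along the cycle gives $y_b$ to $c$.

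Summing over the classes and the four applications, we see that $c$ can receive the marked elements of at least $2s$ distinct tokens. These elements lie in distinct rows, and all the moves used, including those made for parking, are $S$-moves.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spread}]
The marks always occupy the same set of at most $N$ rows. By Lemma~\ref{lem:double} with $t=\lfloor\log N\rfloor+1\le\Lambda$, no set of $1+32m\Lambda^3$ or more tokens is trapped. This holds in every arrangement reachable by moves, and for every choice of the flats $G_j$.

We construct $c_t$, $y_t$, and $Z_t$ for $t=1,\dots,m$ in turn. At step $t$, let $Z=Z_1\cup\dots\cup Z_{t-1}$ and $G_j=\cl(A_j\setminus Z)$. These flats have corank at most $m$. The set $S$ of tokens other than $c_1,\dots,c_{t-1}$ has size at least $N/84-m\ge1+32m\Lambda^3$, so it is not trapped. Perform $S$-moves that give a token $c_t\in S$ a type $(y_t,H)$ with $G_j\not\subseteq H$ for more than $n/4$ indices $j$. For each such $j$, choose an element of $A_j\setminus(Z\cup H)$, and let $Z_t$ consist of these elements. Later steps do not alter the column $c_t$, so (ii) holds at the end.
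\end{proof}

\subsection{Repairing the Columns}\label{sec:repair}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with the arrangement of Proposition~\ref{prop:initial}. It has size $k=n-O(L^5)$ and defect at most $42n$. We show that a defect $N_0$ with $L^6\le N_0\le42n$ can be reduced to at most $N_0/2$ in one \emph{stage}. The stage uses three reservoirs that are disjoint from the support at its start, and it adds no other elements to the support. After at most $2\lceil L\rceil$ stages, the defect is less than $L^6$. We then have at least $k-L^6$ disjoint transversal bases, as required.

Fix a stage, and put
\[
d=\lceil160LN_0/\rho\rceil+1680,\qquad\beta=n-k+6d,\qquad m=177\beta.
\]
Then $d=o(n)$. Since $N_0\ge L^6$ and $\log(4N_0)\le L+8$, for large $n$ we have
\begin{equation}\label{eq:beta}
\beta\le\frac{960N_0}{10^{10}L^3}+O(L^5)\le\frac{2N_0}{10^7\log^3(4N_0)}.
\end{equation}
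While the defect $N$ exceeds $N_0/2$, we lower it by a step that takes at most $8L$ new elements from each of the three reservoirs. There are at most $N_0$ steps. Thus the set $W$ of elements taken so far from any one reservoir has size at most $8LN_0$, and Lemma~\ref{lem:route} applies with our value of $d$.

We now describe one step. By \eqref{eq:beta}, we have $3000\,m\log^3(4N)\le N_0/2<N$, so Proposition~\ref{prop:spread} applies. If (i) holds, the step is complete. Otherwise, pass to the arrangement given by (ii).

For each column $c$, apply Lemma~\ref{lem:route} to each of the three reservoirs. Call a row \emph{central} for $c$ if it belongs to all three resulting sets. At most $6d$ rows are not central for $c$. Call an element \emph{detachable} if it belongs to some $X_c$ and its row is central for $c$. The number of elements of $E$ that are not detachable is at most $n^2-k(n-6d)\le n\beta$.

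At most $4\beta$ rows have more than $n/4$ non-detachable elements. By (A3), at most $168\beta$ columns miss such a row. At most $8\beta$ of the disjoint sets $Z_t$ have more than $n/8$ non-detachable elements. As $m>176\beta$, some index $t$ avoids both exceptions. Write $c=c_t$ and $y=y_t$, and let $A_i$ be a row missed by $c$.

The rainbow set $Z_t$ has at least $n/8>6d$ detachable elements. Choose one, $z$, whose row $j$ is central for $c$. Since $z\notin\cl(B_c-y)$ and $y$ is not detachable, $z$ belongs to a column $c'\ne c$, and $y\in C(z,B_c)$.

Next, take a bijection $\pi:A_i\to B_c$ as in Theorem~\ref{thm:brualdi}. The row $A_i$ has at least $3n/4$ detachable elements. None of them lies in column $c$, at most one lies in column $c'$, and at most $6d$ have a non-detachable image under $\pi$. We can therefore choose a detachable $z'\in A_i$ in a column $c''\notin\{c,c'\}$ such that $\pi(z')$ is detachable. The row $j'$ of $\pi(z')$ is then central for $c$.

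We modify the three columns by Lemma~\ref{lem:augment}, using a different reservoir for each. An arc of an exchange digraph supplies two consecutive terms of an augmenting sequence: a reservoir element that defines the arc, and the base element at its head.
\begin{itemize}
\item In column $c$, begin with $z',\pi(z')$, follow a path from $j'$ to $j$ with at most $4L$ arcs, and end with $z,y$. The path is trivial if $j'=j$. This is an augmenting sequence from $i$ to $y$. The new column meets $A_i$ and no longer contains the surplus element $y$.
\item In column $c'$, the row $j$ is central. Walk from $j$ to another central row and back, stopping at the first return to $j$. This takes at most $8L$ arcs and gives an augmenting sequence from $j$ to $z$. The new column has the same surplus elements and misses the same rows as before, but does not contain $z$.
\item In column $c''$, remove $z'$ in the same way.
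\end{itemize}
The new bases are pairwise disjoint. No element has become surplus and no column misses a new row, so (A1)--(A3) still hold. The defect has decreased by one, which completes the step and the proof.
\end{proof}

\section{Example Incompatible with Removing One Set at a Time}\label{sec:example}

The method of \cite{TY19} for Problem~\ref{prob:main} repeatedly finds a common independent set $X$ such that $E\setminus X$ is independent in both $M_1^{k-1}$ and $M_2^{k-1}$. If this step were always possible for large $k$, it would immediately give $n-O(1)$ disjoint transversal bases in Conjecture~\ref{conj:rota}. We show that it can fail for every $k\ge2$. The construction links copies of an example of McDiarmid (see \cite{Cho09}), which we state for general $k$.

\begin{example}\label{ex:one}
Take $k$ disjoint copies of the complete graph on $\{0,1,2,3\}$. In each copy, replace each of $01$, $02$, and $03$ with $k-1$ parallel edges. Add a further component consisting of $k$ parallel edges $g_1,\dots,g_k$. Let $M_1$ be the graphic matroid of this graph, with ground set $E$. Let $M_2$ be the partition matroid that allows one element from each of the following $3k+1$ classes of size $k$. The $t$-th copy gives three classes:
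\[
\{23\}\cup\{\text{the edges }01\},\qquad\{13\}\cup\{\text{the edges }02\},\qquad\{g_t\}\cup\{\text{the edges }03\}.
\]
The last class consists of the edges $12$ of all the copies.
\end{example}

\begin{proposition}
In Example~\ref{ex:one}, the set $E$ is a union of $k$ disjoint bases of each matroid, but no common independent set has a complement that is independent in $M_1^{k-1}$.
\end{proposition}
\begin{proof}
Both matroids have rank $3k+1$, and $|E|=k(3k+1)$. Each copy is the union of two spanning paths and $k-2$ stars centered at $0$, which gives the first assertion.

Suppose that $X$ is a common independent set and $E\setminus X$ is independent in $M_1^{k-1}$. By counting, $X$ is a common base, so it contains the edge $12$ of some copy. In that copy it also contains one edge from each of the first two classes, and these three edges form a spanning tree. The tree is therefore $\{12,23,02\}$ or $\{12,01,13\}$. In the first case, $X$ avoids all $2k-1$ edges on $\{0,1,3\}$. In the second, it avoids all $2k-1$ edges on $\{0,2,3\}$. Either set has rank two and is dependent in $M_1^{k-1}$, a contradiction.
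\end{proof}

The classes of $M_2$ are not bases of $M_1$ in this example, so it does not bear on the truth of Conjecture~\ref{conj:rota}.

\end{document}
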